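\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[margin=1.15in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
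\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\title[Twisted Triple Products and Mumford Fourfolds]{Twisted Triple Products and Rational Points on Mumford's Abelian Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a totally real cubic field. Let $A/\Q$ be an abelian fourfold without extra endomorphisms whose $L$-function is the twisted triple product $L$-function of a Hilbert modular form of weight $(2,1,1)$ over $L$. Mumford's fourfolds are expected to be of this kind. We prove that $A(\Q)$ is finite if $L(A,1)\neq0$. The proof rests on an explicit reciprocity law modulo $p^m$ for the diagonal curve in a Hilbert modular threefold, which we obtain from the Hodge--Tate period map. It needs no hypothesis on the geometry of an eigenvariety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

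A principal reason for constructing $p$-adic $L$-functions is that reciprocity laws connect them with Galois cohomology, and hence with the Birch and Swinnerton-Dyer conjecture. Kato \cite{Kato} showed in this way that a modular abelian variety of $\GL_2$-type with $L(A,1)\neq0$ has finitely many rational points. Darmon and Rotger \cite{DR} used diagonal cycles and the triple product $p$-adic $L$-function in weights $(2,1,1)$ to prove the analogue for an elliptic curve twisted by a product of two odd Artin representations; see also \cite{BSV}.

The triple product has a twisted form for every totally real cubic \'etale algebra $L$. When $L$ is the product of $\Q$ and a quadratic field, the $p$-adic $L$-function was constructed by Blanco-Chac\'on and Fornea \cite{BCF} for Hida families and by Kazi \cite{Kazi} for finite slope families. Regulator formulae are studied in \cite{BCF,HKM}. Fornea and Jin \cite{FJ} gave an application to elliptic curves over quintic fields, conditional on a conjecture about Eichler--Shimura isomorphisms in families. In these applications the arithmetic object is still an elliptic curve.

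In this paper $L$ is a field. Liu \cite{Liu} treated the balanced weight $(2,2,2)$ in this setting. We consider the weight $(2,1,1)$, where the motive has the Hodge numbers of an abelian fourfold. We call an abelian fourfold $A/\Q$ \emph{modular of weight $(2,1,1)$} if there are a totally real cubic field $L$ and a cuspidal representation $\pi$ of $\GL_2(\A_L)$ such that
\begin{itemize}
\item $\pi$ is holomorphic of weight $(2,1,1)$, and its central character has finite order and is trivial on $\A_\Q^\times$;
\item $L(A,s)=L(s-\frac12,\pi,r)$ up to finitely many Euler factors, where $r$ is the eight-dimensional twisted tensor product representation.
\end{itemize}
Then $L(A,s)$ has a meromorphic continuation by \cite{PSR}. Mumford \cite{Mum} found abelian fourfolds with endomorphism ring $\Z$ whose Hodge group is isogenous to a form of $\SL_2^3$. Explicit families over $\Q$ appear in \cite{BHPS}. The Langlands conjectures predict that those defined over $\Q$ are modular in the above sense. Our main result is the following.

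\begin{mainthm}\label{A}
Let $A/\Q$ be an abelian fourfold with $\End(A_{\bar\Q})=\Z$ which is modular of weight $(2,1,1)$. If $L(A,1)\neq0$, then $A(\Q)$ is finite.
\end{mainthm}

To our knowledge this is the first result of its kind for abelian varieties of dimension greater than two with no extra endomorphisms. For modular abelian surfaces there is the theorem of Loeffler and Zerbes \cite{LZ}, which assumes among other things that an eigenvariety is smooth at the relevant point.

Call a prime $p>64$ \emph{admissible} if the following hold.
\begin{itemize}
\item $p$ splits completely in $L$, and $A$ and $\pi$ are unramified at $p$ with matching Euler factors.
\item $A[p]$ is absolutely irreducible.
\item The Frobenius polynomial of $A$ at $p$ has distinct roots, and their sum is not zero.
\end{itemize}
Such primes exist (Lemma \ref{primes}). Theorem \ref{A} follows from the next statement, where $V=V_pA$.

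\begin{mainthm}\label{B}
Let $A$ be as in Theorem \ref{A}, with $L(A,1)\ne0$, and let $p$ be admissible. Then
\[
H^1(\Q,V)\longrightarrow H^1(\Q_p,V)/H^1_f(\Q_p,V)
\]
is surjective. Consequently every class in $H^1_f(\Q,V)$ is trivial at $p$.
\end{mainthm}

We do not prove that Mumford fourfolds are modular, nor that their Tate--Shafarevich groups are finite.

Let us describe the proof. As in \cite{DR}, we construct four global classes, one for each ordinary refinement of $\pi$ at $p$. They are limits of Abel--Jacobi images of a Shimura curve $X$ in a threefold $S$. The usual way to compute them at $p$ is to prove a regulator formula at cohomological weights and to interpolate it. For this one must know that the Eichler--Shimura isomorphism varies in families without a pole at the weight $(2,1,1)$. On modular curves this comes from Ohta's work \cite{Ohta}. Here the period of $\pi$ is carried by a class $\eta$ in the coherent $H^1$ of $S$, and we argue differently.

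We work modulo $p^m$ at the weight $(2,1,1)$ itself. The Hodge--Tate sequences at the three primes above $p$ give extension classes $\vartheta_1,\vartheta_2,\vartheta_3$. Near a partially ordinary locus, $\eta\cup\vartheta_2\cup\vartheta_3$ is an \'etale class of the required weight. On $X$ the difference $\vartheta_3-\vartheta_2$ is essentially the logarithm of the cyclotomic character. This is the reciprocity law (Theorem \ref{reciprocity}), and it is close in spirit to Kato's computation with Kummer classes. A vanishing theorem (\S\ref{S3}) allows us to extend the class to all of $S$. Hodge--Tate weights at a congruent cohomological weight then show that the choice of extension does not matter (\S\ref{S4}).

Several ingredients are borrowed. The support conditions are those of the higher Coleman theory of Boxer and Pilloni \cite{BP}. The vanishing theorem follows the method of \cite{CGH}. The position of $X$ in $S$ comes from an open orbit, as in \cite{DR,Loe}.

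\section{The setup}\label{S2}

\noindent\textbf{Notation.} Let $A,L,\pi$ be as in Theorem \ref{B}. Number the real embeddings $\sigma_i$ of $L$ so that $\pi$ has weight $2$ at $\sigma_1$. For an admissible $p$, fix $\mathbb C\simeq\bar\Q_p$, and let $\fp_i$ be the prime of $L$ induced by $\sigma_i$. Let $\alpha_i,\beta_i$ be the Satake parameters of $\pi$ at $\fp_i$.

Let $C$ be the completion of $\bar\Q_p$, let $G_p=\mathrm{Gal}(\bar\Q_p/\Q_p)$, and let $\chi$ be the cyclotomic character. Let $E$ be a sufficiently large finite extension of $\Q_p$. All cohomology groups are tacitly tensored over $\Z_p$ with $\cO_E$, on which Galois groups act trivially. The letter $c$ denotes constants independent of the integer $m$ below.

\subsection{The test vector}

\begin{lemma}\label{primes}
There are infinitely many admissible primes. If $p$ is admissible, the $\alpha_i,\beta_i$ have complex absolute value $1$, and $\alpha_2,\beta_2,\alpha_3,\beta_3$ are $p$-adic units. Moreover $A$ is ordinary at $p$, and we may assume that $p^{1/2}\alpha_1$ is a unit.
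\end{lemma}

\begin{proof}
By Faltings \cite[Ch.~IV]{FW}, $A[p]$ is absolutely irreducible for large $p$, and the connected $\ell$-adic monodromy group acts absolutely irreducibly on $V_\ell A$. This representation is minuscule \cite[Cor.~5.11]{Pink}, so its weights have multiplicity one. Hence a general element of the connected group has distinct eigenvalues and non-zero trace. The first claim follows from Chebotarev's theorem.

The Frobenius roots of $A$ are the numbers $p^{1/2}\gamma_1\gamma_2\gamma_3$ with $\gamma_i\in\{\alpha_i,\beta_i\}$, and each $\alpha_i\beta_i$ is a root of unity. This gives the complex absolute values.

At a suitable cusp, the newform of $\pi$ has Fourier coefficient $\sigma_1(x)^{1/2}\lambda_\pi(x\cO_L)$ at a totally positive $x\in\cO_L$, where $\lambda_\pi$ denotes the unitary Hecke eigenvalues. These coefficients are $p$-adically bounded by the $q$-expansion principle. Let $x$ run through the even powers of a generator of a power of $\fp_2$. Then $\sigma_1(x)$ is a unit, and boundedness forces $\alpha_2$ and $\beta_2$ to have the same valuation. So they are units, and likewise $\alpha_3,\beta_3$.

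Finally, the trace of Frobenius is a non-zero integer of size at most $8\sqrt p<p$. So some Frobenius root is a unit, and then four of them are.
\end{proof}

A \emph{refinement} is an ordering of $\{\alpha_2,\beta_2\}$ and of $\{\alpha_3,\beta_3\}$. We fix one until \S\ref{S6}. Let $e,f$ be the standard basis of $\Z_p^2$. Choose $u=(u_i)\in\SL_2(\Z_p)^3$ such that the vectors $v_i=u_if$ span three distinct lines modulo $p$. Put
\[
t=(\mathrm{diag}(p,1))_{i=1,2,3},\qquad g_m=ut^m .
\]

\begin{prop}\label{period}
There are an indefinite quaternion algebra $B/\Q$, split at $p$, and a vector $\phi$ in the transfer of $\pi$ to $(B\otimes L)^\times$ with the following properties.
\begin{enumerate}
\item $\phi$ has weight $(-2,1,1)$ at infinity.
\item At $\fp_i$ it is an Iwahori vector, on which the double coset of $\mathrm{diag}(p,1)$ acts by $p^{1/2}\alpha_i$.
\item There is $c_0\neq0$ such that, for all $m\geq1$,
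\[
\int_{\A^\times B^\times\backslash B_\A^\times}\phi(xg_m)\,dx=c_0\,(p^{-3/2}\alpha_1\alpha_2\alpha_3)^m .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Since $L(\frac12,\pi,r)\neq0$, the period integral is non-zero for some $B$ by \cite{PS}; see also \cite[Thm.~1.1]{Ich}. Neither $\pi_{\sigma_2}$ nor $\pi_{\fp_1}$ is square integrable, so $B$ is split at $\infty$ and at $p$. Choose a pure tensor with non-zero period. We change it at these two places.

Let $D_a^\pm$ be the holomorphic and antiholomorphic representations of $\SL_2(\mathbb R)$ of weight $a$. We have $D_a^\pm\otimes D_b^\pm=\bigoplus_{j\geq0}D^\pm_{a+b+2j}$. So a non-zero invariant form on $\pi_\infty$ is non-zero on a vector of weight $\pm(-2,1,1)$. The two signs are exchanged by $\mathrm{diag}(1,-1)$.

At $p$, realize $\pi_{\fp_i}$ as induced from the lower Borel subgroup $P^-$. Let $N_r$ be the group of upper unipotent matrices with entry in $p^r\Z_p$. Take the $N_0$-invariant function $\phi_i$ supported on $P^-N_0$ with $\phi_i(1)=1$. For the appropriate order of the inducing characters it satisfies (2). Its translate by $u_i\,\mathrm{diag}(p^m,1)$ is supported on $P^-N_mu_i^{-1}$, and takes the value $(p^{1/2}\alpha_i)^m$ on $N_mu_i^{-1}$. The product of the three supports lies in the open $\GL_2(\Q_p)$-orbit of $\mathbb P^1(\Q_p)^3$.

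The other orbits carry no invariant functional. Indeed the inducing characters are unitary, whereas such a functional would force a product of them to equal a non-trivial power of $|\cdot|$. So on the open orbit our form is a non-zero multiple of integration against the invariant density. The support has volume proportional to $p^{-3m}$, and the density is constant on it. This gives (3).
\end{proof}

\subsection{The Shimura varieties}

Let $G\subset(B\otimes L)^\times$ be the $\Q$-group of elements whose reduced norm $\nu$ lies in $\mathbb G_m$. It gives a Shimura datum of PEL type with reflex field $\Q$. Fix a neat tame level $K^p$ fixing $\phi$, and a finite set $\Sigma$ containing $p$ and all primes at which any of our data ramify.

Let $K_m\subset G(\Z_p)$ be the subgroup which is upper triangular modulo $p^m$, and let $S_m$ be the threefold of level $K^pK_m$. Let $X_m$ be the Shimura curve of $B^\times$ with the induced tame level, and with level $\Z_p^\times(1+p^mM_2(\Z_p))$ at $p$. Right translation by $g_m$ gives a finite map
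\[
\iota\colon X_m\longrightarrow S_m .
\]
These varieties are proper unless $B=M_2(\Q)$. A star denotes the minimal compactification.

The three standard representations of $G(\Z_p)$ give local systems on $S_m$ with Hodge--Tate filtrations
\begin{equation}\label{HT}
0\to\fl_i\to\Z_p^2\otimes\hO^+\to\fw_i\to0,\qquad i=1,2,3 .
\end{equation}
Let $\vartheta_i\in H^1(S_{m,\Q_p},\fw_i^{-1}\otimes\fl_i)$ be the pro-\'etale class of \eqref{HT}. After inverting $p$, these sequences are equivariant for $G(\A_f)$. We then have $\fw_i=\omega_i\otimes\hO$ and $\fl_i=\mathrm{Lie}_i\otimes\hO(1)$, where $\omega_i$ and $\mathrm{Lie}_i$ are the usual automorphic line bundles \cite{Sch15,CS}. The local system $\nu$ is $\Z_p(1)$. Put
\[
\cL=\omega_2\otimes\mathrm{Lie}_3^{-1},\qquad
\cN=\fw_2^{-1}\otimes\fl_3=\fw_3^{-1}\otimes\fl_2=\fw_2^{-1}\otimes\fw_3^{-1}\otimes\nu .
\]
Then $\cN^{-1}(1)$ is a lattice in $\cL\otimes\hO$, and $\iota^*\cL=\Omega^1_{X_m}$. On $S_m^*$, the symbol $\cL$ denotes the sheaf of cuspidal sections. By \cite{LS} it computes the cuspidal cohomology of a toroidal compactification.

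The form $\phi$ defines a Dolbeault class $\eta\in H^1(S_1^*,\cL)$ \cite{Har}. The Serre trace of $\iota^*\eta$ is the period in Proposition \ref{period}, multiplied by a constant and by $\#\mathrm{PGL}_2(\Z/p^m)$. Thus
\begin{equation}\label{trace}
p^{-m}\Tr_{X_m}(\iota^*\eta)=c_1\,(p^{1/2}\alpha_1\alpha_2\alpha_3)^m,\qquad c_1\neq0 .
\end{equation}
The valuation of this number does not depend on $m$.

At infinite level, write $\fl_i[1/p]=\langle z_ie+f\rangle$. The map $(z_1,z_2,z_3)\colon S_\infty^*\to(\mathbb P^1)^3$ is the Hodge--Tate period map. We let $G(\Q_p)$ act on cohomology on the left, so that it moves supports by M\"obius transformations. In particular $t$ acts by $z_i\mapsto pz_i$. The sets
\[
Y_i=\{|z_i|\geq|p|^{-m}\},\qquad Z_i=\{|z_i|<|p|^{-m}\}
\]
descend to complementary open and closed subsets of the adic space $S_m^*$. We put
\[
Y=Y_2\cap Y_3,\qquad Z'=Z_1\cap(Z_2\cup Z_3).
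\]
The set $\iota^{-1}(Z_i)$ is the locus in $X_m^*$ where the Hodge--Tate line reduces to the line of $v_i$. These three loci are disjoint. Therefore
\begin{equation}\label{disjoint}
\iota^{-1}(Z_1)\subset\iota^{-1}(Y),\qquad\iota^{-1}(Z')=\emptyset .
\end{equation}

\subsection{Hecke operators and coefficients}

Write diagonal elements of $G(\Q_p)$ as $s=(\mathrm{diag}(a_i,d_i))_i$, and put $\kappa(s)=\nu(s)/d_2d_3$. Let $T^+$ be the monoid of those $s$ whose entries are powers of $p$ and which satisfy $a_i/d_i\in\Z_p$.

Let $\T$ be the commutative $\cO_E$-algebra generated by the spherical Hecke operators outside $\Sigma$ and by the operators $U_s=\sum_n ns$ for $s\in T^+$. Here $n$ runs over $N_0^3/sN_0^3s^{-1}$. Write $U=U_t$. Each $ns$ maps $Z_i$ into itself. So $\T$ acts on the cohomology of intersections of the $Y_i$, with supports in unions and intersections of the $Z_i$.

Let $\theta\colon\T\to\cO_E$ be given by the eigenvalues of $\phi$ outside $\Sigma$, and by
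\begin{equation}\label{theta}
\theta(U_s)=(a_1/d_1)^{1/2}\prod_i\alpha_i^{v(a_i)}\beta_i^{v(d_i)} .
\end{equation}
This is $\kappa(s)^{-1}$ times the eigenvalue of $U_s$ on $\phi$. It is a unit by Lemma \ref{primes}. Let $\fm$ be the maximal ideal of $\T$ containing $p$ and $\ker\theta$.

Let $\kappa_m=\Z/p^m$, with $K_m$ acting by $\kappa$ on its diagonal entries and $T^+$ acting trivially. For each $m$ choose integers $h_1$ and $h=h_2=h_3$, divisible by $p-1$, with
\begin{equation}\label{weights}
h_1\equiv0,\quad 2h\equiv-1\pmod{p^m},\qquad 3<h<h_1<2h .
\end{equation}
Let $\epsilon$ be the Teichm\"uller lift of $\kappa_1$, and put
\[
W=\epsilon\otimes W_1\otimes W_2\otimes W_3,\qquad W_i=\mathrm{TSym}^{2h_i}(\Z_p^2)\otimes\nu^{-h_i},
\]
where $\mathrm{TSym}$ denotes symmetric tensors. Scale the action of $T^+$ so that it fixes the lowest weight vector.

The lowest weight coordinate gives an equivariant surjection $W/p^m\to\kappa_m$ whose kernel is killed by $t^m$. So it is an isomorphism on cohomology once $U$ is inverted. The operator $U^r$ on $S_m$ factors through pullback to $S_{m+r}$, and on $S_{m+r}$ it factors through $S_m$. So cohomology with $U$ inverted does not depend on the level. These are Hida's usual lemmas.

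\subsection{Cohomology}\label{coh}

We omit the stars and extend all \'etale sheaves by zero across the cusps. In particular $R\Gamma(S_m,W)$ is cohomology with compact support. For a locally free $\hO^+$-module $\mathcal F$, we define cohomology as the derived limit of the cohomology of the sheaves $\mathcal F/p^r$. It is a module over cohomology without support at the cusps, which is where the $\vartheta_i$ live. A cusp form vanishes modulo $p^r$ near the cusps, so the cohomology of $\cL$ maps to that of $\cN^{-1}(1)$ with $p$ inverted.

Cohomology is geometric unless a base field or a Galois group is displayed. Complexes lie in derived $\infty$-categories, so that fibres are functorial. We use the following facts.

\begin{enumerate}
\item[(C1)] For a local system $\mathbb L$ of finite $p$-groups on $S_m$ or $X_m$, the natural map from $R\Gamma(\mathbb L)\otimes\cO_C$ to $R\Gamma(\mathbb L\otimes\cO^+)$ is an almost isomorphism \cite[Thm.~5.1]{Sch13}, \cite[Thm.~3.13]{SchS}.
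\item[(C2)] Let $\mathcal E$ be an automorphic vector bundle. The cohomology of $\mathcal E\otimes\hO$ is the abutment of a $G_p$-equivariant spectral sequence with terms $H^a(\mathcal E\otimes\Omega^j(\log D)(-D))\otimes C(-j)$. These are computed on a toroidal compactification with boundary $D$ \cite{Sch13,LLZ}. In particular the cohomology is finite-dimensional, with constituents $C(-j)$ for $0\leq j\leq3$.
\item[(C3)] On $X_m$, cup product with the class $\vartheta$ of the Hodge--Tate sequence, followed by the \'etale trace, is a fixed non-zero multiple of the Serre trace on $H^1(\Omega^1)$. This is the identification of $\vartheta$ with the Faltings extension \cite{Fal}, \cite[\S4.2]{Pan}, \cite{RC}.
\item[(C4)] $H^1(G_p,\cO_C)$ has bounded torsion. Modulo torsion it is a lattice in the line spanned by $\log\chi$ \cite{Tate}.
\end{enumerate}

An almost morphism becomes an actual one after multiplication by $p$. We do this a bounded number of times, and absorb the result into constants $p^c$.

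In (C2), the cohomology of a lattice has bounded torsion. To see this, map finite free $\cO_C$-modules to the complex so as to get an isomorphism after inverting $p$. The cohomology of the cone is derived $p$-complete and $p$-power torsion, so it is killed by a power of $p$.

\section{A vanishing theorem}\label{S3}

Let $P_0=\bigcap_mK_m$. For a closed subgroup $\Gamma\subset G(\Z_p)$, a quotient by $\Gamma$ means the limit over the open subgroups containing $\Gamma$. The Hochschild--Serre spectral sequence is valid for sheaves extended by zero \cite[\S2.2]{CGH}.

\begin{lemma}\label{perfectoid}
Let $\Omega\subset S_\infty^*$ be defined by imposing, for each $i$, either $|z_i|\leq1$ or $|z_i|=1$. Let $\Gamma\subset P_0$ be a closed subgroup preserving $\Omega$. Then $H^j(\Omega/\Gamma,\cO^+/p)$ is almost zero for $j>0$.
\end{lemma}

\begin{proof}
The group $P_0$ stabilizes a Lagrangian in the Tate module of the universal abelian scheme. So the tower $(S_m^*)$ maps by finite maps to a Siegel tower of level $\Gamma_0(p^m)$. There, small neighbourhoods of the anticanonical locus become affinoid perfectoid in the limit \cite[\S III.2]{Sch15}. The same then holds for their preimages in $S^*_\infty/P_0$, by perfectoidization \cite[Thm.~10.11]{BS}, \cite[\S5]{HJ}.

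By \cite[\S III.3]{Sch15}, for large $r$ such a preimage contains the locus where every $z_i$ is within $|p|^r$ of $\Z_p$. This locus is a $P_0$-stable Weierstrass domain at infinite level. A stable Weierstrass or Laurent domain descends to a rational subset of the quotient: approximate its defining functions on a finite cover of the quotient, and use the coefficients of their characteristic polynomials. Translation by $t^{-r}$ identifies the resulting affinoid perfectoid with $\{|z_i|\leq1\text{ for all }i\}/P_0$.

Passing to a limit of finite covers and then to a stable Laurent domain, we find that $\Omega/\Gamma$ is affinoid perfectoid. Its cuspidal locus is Zariski closed. So that locus is also affinoid perfectoid, and restriction of $\cO^+$ to it is almost surjective \cite[Thm.~7.4, Rem.~7.5]{BS}. The lemma follows from almost acyclicity.
\end{proof}

\begin{prop}\label{vanishing}
Let $\mathbb L$ be a finite abelian $p$-group with an action of the monoid generated by $K_m$ and $t$. Let $I,J\subset\{1,2,3\}$ be disjoint, and put $Z_I=\bigcap_{i\in I}Z_i$ and $Y_J=\bigcap_{j\in J}Y_j$. Then
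\[
H^q_{Z_I}(Y_J,\mathbb L\otimes\cO^+)[U^{-1}]\qquad\text{and}\qquad H^q_{Z'}(S_m,\mathbb L\otimes\cO^+)[U^{-1}]
\]
are almost zero for $q>3$.
\end{prop}

\begin{proof}
The localization sequences reduce us to the first group, with $I\cup J=\{1,2,3\}$. A class which dies on $S_{m+r}$ is killed by $U^r$. So it suffices to prove almost vanishing at level $P_0$, or at the level of its pro-$p$ Sylow subgroup. By d\'evissage we may then take $\mathbb L=\mathbb F_p$.

The Sylow subgroup is $\Gamma_0\times\Gamma_1\times\Gamma_2\times\Gamma_3$. Here $\Gamma_0=1+p\Z_p$ is central. For $i\geq1$ the group $\Gamma_i=\Gamma_i'\ltimes N_0$ lies in the $i$-th copy of $\SL_2(\Z_p)$, with $\Gamma_i'\simeq\Z_p$ diagonal.

By excision, support in $Z_i$ is computed by the fibre of restriction from $\{|z_i|\leq|p|^{-m}\}$ to $\{|z_i|=|p|^{-m}\}$. Let $\Omega\subset Y_J$ be defined by one of these two conditions for each $i\in I$. It is enough to show that the cohomology of $\Omega/\prod_{i=0}^3\Gamma_i$ almost vanishes in degrees greater than $\#J$.

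Consider more generally the groups
\[
\Gamma=\Gamma_0\times\prod_{i\in I}\Gamma_i\times\prod_{j\in J}\Lambda_j,\qquad\Lambda_j\in\{1,\Gamma_j',\Gamma_j\}.
\]
Let $d$ be the number of $j$ with $\Lambda_j=\Gamma_j$. We show by induction that the cohomology of $\Omega/\Gamma$ almost vanishes in degrees greater than $d$.

If $d=0$, translate by the element of $G(\Q_p)$ with components $\left(\begin{smallmatrix}p^m&0\\0&1\end{smallmatrix}\right)$ for $i\in I$ and $\left(\begin{smallmatrix}0&-1\\p^m&0\end{smallmatrix}\right)$ for $j\in J$. This puts us in the situation of Lemma \ref{perfectoid}.

If $d>0$, choose $j$ with $\Lambda_j=\Gamma_j$. Let $Q$ be the cohomology in degree $d-1$ when $\Lambda_j$ is replaced by $1$. The inductive hypothesis for $\Lambda_j=1$ and for $\Lambda_j=\Gamma_j'$ shows that $H^1(\Gamma_j',Q)=Q_{\Gamma_j'}$ is almost zero. The group $\Gamma_j$ is a pro-$p$ Poincar\'e group of dimension two, and $Q$ is killed by $p$. Hence $H^2(\Gamma_j,Q)=Q_{\Gamma_j}$, which is a quotient of $Q_{\Gamma_j'}$. This is the only term of the Hochschild--Serre spectral sequence in degree greater than $d$.
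\end{proof}

\begin{cor}\label{free}
There is a finite free $\cO_E$-module $M$, with commuting actions of $\T$ and $G_{\Q,\Sigma}$, which has the following property. For each $m$, the complex $R\Gamma(S_m,W(1))_\fm$ is a finite free module $M_W$ placed in degree $3$, and
\[
M_W/p^m=H^3(S_m,\kappa_m(1))_\fm=M/p^m .
\]
\end{cor}

\begin{proof}
By (C1) and Proposition \ref{vanishing}, the ordinary cohomology of $S_1$ with coefficients in any character of $K_1$ modulo $p$ vanishes above degree $3$. Poincar\'e duality and the Atkin--Lehner element show that ordinary cohomology without support at the cusps vanishes below degree $3$.

The two kinds of cohomology agree after localizing at $\fm$. Indeed, an eigensystem in the cohomology of the boundary comes from a character of the diagonal torus, so its eight-dimensional Galois representation is reducible. The one attached to $\fm$ is the dual of $A[p]$.

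Thus $R\Gamma(S_1,\kappa_1)_\fm$ is concentrated in degree $3$. The corollary follows from Hida's lemmas and Nakayama's lemma, with $M=\varprojlim H^3(S_m,\kappa_m(1))_\fm$.
\end{proof}

We fix a finitely generated subalgebra $\T_0\subset\T$ containing all $U_s$. We take it large enough to have the same image as $\T$ in $\End\big(M\oplus H^*(S_1,\kappa_1)\big)\times\cO_E$, where the map to the last factor is $\theta$.

\section{The diagonal classes}\label{S4}

In this section and the next we fix $m$, and write $S=S_m$ and $X=X_m$. We also fix a Frobenius element $\varphi\in G_p$ with $\chi(\varphi)=1$, and an element $\tau$ of inertia with $\chi(\tau)=1+p$.

\subsection{The Galois action}

\begin{prop}\label{galois}
\begin{enumerate}
\item The eigenspace $M[\ker\theta][1/p]$ is a direct sum of copies of $V^\vee$.
\item There are saturated submodules $M_W^+\subset M_W^\sharp\subset M_W$, stable under $G_p$ and $\T$. The three graded pieces are successive extensions of characters. On inertia each is $\chi^a$ times a character of order dividing $p-1$, with the following exponents $a$:
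\[
\begin{array}{ll}
M_W^+:&h_1+2h+1,\quad h_1,\quad h_1,\quad 2h-h_1;\\
M_W^\sharp/M_W^+:&h_1-2h-1;\\
M_W/M_W^\sharp:&-h_1-1,\quad-h_1-1,\quad-h_1-2h-2.
\end{array}
\]
\item There are operators $\mathbf u_1,\dots,\mathbf u_8$ on the ordinary part with the following property. Put $F(x)=\prod_{j=1}^4(x-\mathbf u_j)$. Then $F(\varphi)=0$ on $M_W^+$, and $\varphi=\mathbf u_5$ on $M_W^\sharp/M_W^+$. The $\mathbf u_j$ are the operators $U_s$ for the eight Weyl conjugates $s$ of $t$, or else all their inverses, numbered independently of $m$ and of the refinement.
\end{enumerate}
\end{prop}

In (3), $s\mapsto U_s$ is extended multiplicatively to the group generated by $T^+$. The alternative reflects the sign convention for canonical models, and it plays no role below.

\begin{proof}
The tower of $G$ is closed in that of $(B\otimes L)^\times$, and is a union of its connected components. So $M_W\otimes\bar\Q_p$ is a quotient of cuspidal cohomology of the larger group, in the even weights $2h_i+2$. By \cite{BL,Nek} this cohomology is semisimple. Each automorphic representation $\pi'$ contributes copies of the suitably normalized tensor induction of its two-dimensional Galois representation.

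As $U$ is a unit, every $\pi'$ that occurs is nearly ordinary. By \cite{Wiles,Hida} its representation at $\fp_i$ is an extension of two characters. The subcharacter has exponent $h_i$ and the quotient has exponent $-h_i-1$. Both are determined by the character through which the diagonal torus acts on the ordinary line. Taking the tensor product and twisting by $\chi$ gives (2) and (3).

The action of $G_{\Q,\Sigma}$ on $M_W$ satisfies the Cayley--Hamilton identity of an eight-dimensional pseudocharacter. Its value at a Frobenius element outside $\Sigma$ is a Hecke operator which does not depend on $W$, and $\theta$ sends this operator to the trace on $V^\vee$. Reduce modulo $p^m$ and let $m$ grow. By Chebotarev's theorem, $M[\ker\theta]$ satisfies the Cayley--Hamilton identity of $V^\vee$. Since $V^\vee$ is absolutely irreducible, the corresponding quotient of the group algebra is $\End(V^\vee)$ \cite[Thm.~2.22]{Che}. This proves (1).
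\end{proof}

By \eqref{theta}, up to simultaneous inversion the eight numbers $\theta(\mathbf u_j)$ are
\[
p^{1/2}\alpha_1\gamma_2\gamma_3\quad\text{and}\quad p^{-1/2}\beta_1\gamma_2\gamma_3,\qquad\gamma_i\in\{\alpha_i,\beta_i\}.
\]
Admissibility and the complex absolute values give the following.
\begin{equation}\label{distinct}
\begin{gathered}
\text{The $\theta(\mathbf u_j)$ are distinct and different from $1$.}\\
\text{The four refinements give four distinct values of $\theta(\mathbf u_5)$.}
\end{gathered}
\end{equation}

\subsection{Definition of the classes}

The polynomial
\[
\det(x_2,x_3)^{2h-h_1}\det(x_1,x_2)^{h_1}\det(x_1,x_3)^{h_1}
\]
defines a $\GL_2$-invariant linear form on $W_1\otimes W_2\otimes W_3$. Composing it with the normalized action of $g_m$ gives a map $\lambda\colon\iota^*W\to\Z_p$. Modulo $p^m$, the operator $t^m$ is the projection to the lowest weight vector, and the $\det(v_i,v_j)$ are units. So $\lambda$ modulo $p^m$ is a unit multiple of the map $\iota^*W\to\iota^*\kappa_m=\Z/p^m$.

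Regard $\cK=R\Gamma(S,W(1))$ as a complex of continuous $G_{\Q,\Sigma}$-modules. The image of $\T_0$ in $\End(\cK)\times\cO_E$, where the second map is $\theta$, is a finite $\cO_E$-algebra. So there is $\mathbf e\in\T_0$ which equals $F(1)$ on the local factor at $\fm$ and vanishes on the other factors. By \eqref{distinct}, $\theta(\mathbf e)$ is non-zero. It does not depend on $m$. Define
\[
b=\Tr_X\circ\lambda\circ\iota^*\circ\mathbf e\colon\cK\longrightarrow\Z_p[-2].
\]
This map factors through the summand $M_W[-3]$, and so defines the \emph{diagonal class}
\[
\Delta_m\in\mathrm{Ext}^1_{G_{\Q,\Sigma}}(M_W,\Z_p)=H^1(G_{\Q,\Sigma},M_W^\vee).
\]

\begin{lemma}\label{balanced}
Put $\bar M_W=M_W/M_W^+$. The restriction of $\Delta_m$ to $G_p$ comes from a class $\bar\Delta_m\in H^1(G_p,\bar M_W^\vee)$.
\end{lemma}

\begin{proof}
We have $\Delta_m=F(1)\Delta'$, where $\Delta'$ is defined with the idempotent in place of $\mathbf e$. The class $\Delta'$ is a projection of the Abel--Jacobi image of a cycle on a power of the universal abelian scheme, over a cover of $S$ that trivializes $\epsilon$. So it is de Rham at $p$ \cite[Thm.~B]{NN}.

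All exponents of $(M_W^+)^\vee$ are negative, so its group $H^1_g$ vanishes. Hence the image of $\Delta'$ in $H^1(G_p,(M_W^+)^\vee)$ is torsion. The torsion subgroup is a quotient of $H^0(G_p,(M_W^+)^\vee\otimes\Q_p/\Z_p)$. This group is killed by $F(1)$, because $F(\varphi)=0$ on $M_W^+$.
\end{proof}

Let $0\to\Z_p\to\bar N\to\bar M_W\to0$ be the extension given by $\bar\Delta_m$. All exponents of $\bar N$ are at most $0$.

\subsection{Classes with support}

Write $\mathbf e$ as a linear combination of Hecke correspondences. Then $b$ is given by a finite disjoint union of curves $\iota'\colon X'\to S$, a map $\lambda'\colon\iota'^*W\to\Z_p$, and the trace on $X'$. The Hecke correspondences preserve the $Z_i$, so \eqref{disjoint} also holds for $\iota'$.

For $r\geq1$ consider the fibre sequence
\[
\cC_r'=R\Gamma_{Z'}(S)\longrightarrow\cC_r=R\Gamma_{Z_1}(S)\longrightarrow\cC_r''=R\Gamma_{Z_1}(Y),
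\]
with coefficients in $W(1)\otimes\cO^+/p^r$. By \eqref{disjoint} and excision on $X'$, the map $b$ is defined on $\cC_r''$. Using (C1) and Lemma \ref{balanced}, we obtain an almost morphism of fibre sequences of discrete $G_p$-modules:
\begin{equation}\label{diagram}
\begin{tikzcd}
\cC_r'\arrow[r]\arrow[d,"\psi'"]&\cC_r\arrow[r]\arrow[d,"\psi"]&\cC_r''\arrow[d,"b"]\\
(\bar N\otimes\cO_C/p^r)[-3]\arrow[r]&(\bar M_W\otimes\cO_C/p^r)[-3]\arrow[r,"\bar\Delta_m"]&(\cO_C/p^r)[-2].
\end{tikzcd}
\end{equation}
These diagrams are compatible as $r$ varies.

\begin{prop}\label{lower}
Let $y\in H^3(\cC_m')$ and $x\in H^3(\cC_m)$. For all large $s$ we have
\[
p^c\,\psi'(U^sy)=0,\qquad p^c\,\psi(U^sx)\in(M_W^\sharp/M_W^+)\otimes\cO_C/p^m .
\]
\end{prop}

\begin{proof}
Let $\mathcal I_i=\fl_i^{2h_i}\otimes\nu^{-h_i}\subset W_i\otimes\hO^+$. Consider the subbundle
\[
\cV=\epsilon\otimes\mathcal I_1\otimes(\mathcal I_2\otimes W_3+W_2\otimes\mathcal I_3)(1)\ \subset\ W(1)\otimes\hO^+ .
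\]
It is preserved by the Hecke correspondences. On $X$ the three Hodge--Tate lines coincide, so $\lambda'$ vanishes on $\cV$. This gives a $G_p$-equivariant almost morphism
\[
\psi_\cV\colon R\Gamma(S,\cV)\longrightarrow(\bar N\otimes\cO_C)[-3].
\]
On $R\Gamma_{Z'}(S,\cV/p^r)$ it agrees with $\psi'$. Indeed, both are induced by the map from $\cV$ to the fibre of $\lambda'\colon W(1)\otimes\hO^+\to\iota'_*\hO^+(1)$.

After inverting $p$, the bundle $\cV$ is filtered by sheaves $\mathcal E\otimes\hO(a)$ with $\mathcal E$ automorphic and $a\geq h_1+1$. By (C2), the constituents of $H^3(S,\cV)[1/p]$ are of the form $C(a)$ with $a\geq h_1-2>0$. Those of $\bar N\otimes C$ have $a\leq0$. So $\psi_\cV$ vanishes on $H^3(S,\cV)$.

Let $p^d$ kill the torsion of $H^4(S,\cV)$; here $d$ may depend on $m$. Then $p^d$ times any class in $H^3(S,\cV/p^r)$ lifts to $H^3(S,\cV)$. So the image of $H^3(S,\cV/p^r)$ in $\bar N\otimes\cO_C/p^r$ is killed by $p^d$. Take $r=m+d$. Since $\bar N$ is free, this image is zero modulo $p^m$.

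By Proposition \ref{vanishing}, the class $pU^sy$ lifts to some $\tilde y\in H^3(\cC_r')$ when $s$ is large. We claim that $U^{s'}\tilde y$ comes from $H^3_{Z'}(S,\cV/p^r)$ whenever $s'\geq m+r$. The set $Z'$ has an open neighbourhood on which $|z_1|\leq|p|^{-m}$ and $\min(|z_2|,|z_3|)\leq|p|^{-m}$. On the translate of this neighbourhood by $t^{s'}$, the line $\fl_1$ and one of the lines $\fl_2,\fl_3$ are spanned by $f$ modulo $p^r$. So the lowest weight vector lies in $\cV/p^r$ there. But $t^{s'}$ maps $W/p^r$ into the span of that vector. The claim follows by excision, and this proves the first assertion.

For the second, repeat the argument with $\epsilon\otimes\mathcal I_1\otimes W_2\otimes W_3(1)$ in place of $\cV$, with $Z_1$ in place of $Z'$, and with $M_W/M_W^\sharp$ in place of $\bar N$. The source now has exponents at least $h_1-2h-2$, and the target has exponents at most $-h_1-1$. These ranges are disjoint by \eqref{weights}.
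\end{proof}

\section{The explicit reciprocity law}\label{S5}

\subsection{The coherent class with support}

\begin{lemma}\label{support}
For some $m_0$, the class $\eta$ lifts to a class in $H^1_{Z_1}(S_{m_0,\Q_p},\cL)$ with the same eigenvalues under $\T$.
\end{lemma}

\begin{proof}
Let $\mathrm{Ha}$ be the partial Hasse invariant at $\fp_1$. For small rational $\delta\geq0$, let $Y(\delta)\subset S_1^*$ be the locus where $|\mathrm{Ha}|\geq|p|^\delta$ and the level subgroup at $\fp_1$ is the canonical one. Let $U'=U_s$ for $s=(\mathrm{diag}(p,p^{-1}),1,1)$. It acts on $\eta$ by the unit $a=p\alpha_1/\beta_1$. We show that $U'-a$ is invertible on $H^*(Y(\delta),\cL)$ for small $\delta>0$. For this we may extend scalars.

Let $\mathfrak S$ be the integral minimal compactification of level prime to $p$. The direct image of $\cL$ from Iwahori level at $\fp_2$ and $\fp_3$ has an integral model $\mathcal E$ on $\mathfrak S$, which is locally free away from the cusps. Through the canonical subgroup, $H^*(Y(\delta),\cL)$ is the cohomology of $\mathcal E$ on the locus $\mathfrak S(\delta)=\{|\mathrm{Ha}|\geq|p|^\delta\}$.

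The operator $U'$ is the trace of the map $\Phi\colon\mathfrak S(\delta)\to\mathfrak S(p^2\delta)$ given by the canonical subgroup of level $\fp_1^2$, followed by restriction. This map does not change the $\fp_2$- and $\fp_3$-divisible groups, so $\Phi^*\mathcal E=\mathcal E$ integrally.

Work over a small formal affine of $\mathfrak S$, and let $g$ be a section of norm at most $1$ over its preimage in $\mathfrak S(\delta)$. Then $|\Tr g|\leq1$ on $\mathfrak S(p^2\delta)$. On $\mathfrak S(0)$ the map $\Phi$ lifts a purely inseparable map of degree $p^2$, so $|\Tr g|\leq|p|$ there. The logarithm of the norm on $\mathfrak S(\delta')$ is a convex function of $\delta'$; one sees this by expanding in powers of $\mathrm{Ha}^{-1}$, as the divisor of $\mathrm{Ha}$ is reduced. Hence
\[
|\Tr g|\leq|p|^{1-p^{-2}}\quad\text{on }\mathfrak S(\delta).
\]
Near the cusps $\mathrm{Ha}$ is a unit, and the estimate on $\mathfrak S(0)$ already suffices.

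Thus $U'$ is divisible by a positive power of $p$ on the sheaf of sections of norm at most $1$. The cohomology of this sheaf is derived $p$-complete, so $U'-a$ is invertible on it.

It follows that $\eta$ has a unique lift with support in the complement of $Y(\delta)$ which is killed by $U'-a$. By uniqueness, this lift is an eigenvector for $\T$. Finally, the locus $z_1=\infty$ is $\fp_1$-ordinary, with canonical subgroup generated by $e$. By quasi-compactness, $Y_1$ maps into $Y(\delta)$ for large $m$.
\end{proof}

We keep the name $\eta$ for this lift, and assume $m\geq m_0$ from now on. After multiplying $\eta$ by a power of $p$, it comes from the cohomology of the lattice $\cN^{-1}(1)$. Define
\[
\tilde\eta=\eta\cup\vartheta_2\cup\vartheta_3\in H^3_{Z_1}(Y_{\Q_p},\cN(1)).
\]

On $Y$ at infinite level, the image $\bar f_i$ of $f$ generates $\fw_i$ for $i=2,3$, and the image of $e$ is divisible by $p^m$. So $\mathbf n=\bar f_2^{-1}\bar f_3^{-1}(e\wedge f)$ generates $\cN$, and gives an isomorphism
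\[
\cN/p^m\simeq\kappa_m\otimes\cO^+ .
\]
An element $s\in T^+$ multiplies $\mathbf n$ by $\kappa(s)$. We divide the natural action on $\cN$ by this factor, which makes the isomorphism equivariant.

The classes $\vartheta_i$ are invariant under $G(\A_f)$. So by the projection formula, $\T$ acts on $\tilde\eta$ through $\theta$ up to torsion. Since $\T_0$ is finitely generated, we may multiply $\eta$ by a further power of $p$ so that $\T_0$ acts exactly through $\theta$. Both scalings are made once, at level $m_0$.

As $\lambda$ factors through $\kappa_m$ modulo $p^m$, the class $b(\tilde\eta)\in H^1(G_p,\cO_C/p^m)$ is defined.

\subsection{The value on the curve}

\begin{theorem}\label{reciprocity}
The class $b(\tilde\eta)$ is the reduction of a class in $H^1(G_p,\cO_C)$ whose image in $H^1(G_p,C)$ is a unit multiple of
\[
c_2\,p^{-m}\Tr_X(\iota^*\eta)\cdot\log\chi .
\]
Here $c_2\neq0$ does not depend on $m$. In particular $b(\tilde\eta)$ has order at least $p^{m-c}$.
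\end{theorem}

\begin{proof}
The operator $\mathbf e$ contributes the constant $\theta(\mathbf e)$. So we must compute the trace of $\iota^*\tilde\eta$, with $\iota^*\cN/p^m$ trivialized by $\mathbf n$. This class lives on $X^\circ=\iota^{-1}(Y)$, and its support is closed in $X$.

Let $0\to\fl\to\Z_p^2\otimes\hO^+\to\fw\to0$ be the Hodge--Tate sequence of $X$. The $i$-th standard lattice pulls back to $\Z_pv_i+p^m\Z_p^2$. On $X^\circ$ the images $\bar v_2,\bar v_3$ both generate $\fw$. Hence
\[
\iota^*\fw_i=\fw,\qquad\iota^*\fl_i=p^m\fl\quad(i=2,3),\qquad\iota^*\cN=p^m\Hom(\fw,\fl).
\]

On the infinite tower over $X^\circ_{\Q_p}$, let $\rho_i\colon\fw\to\Z_p^2\otimes\hO^+$ be the splitting sending $\bar v_i$ to $v_i$. Let $\gamma$ run over the group $\Z_p^\times(1+p^mM_2(\Z_p))$ of the tower. Then $\iota^*\vartheta_i\in H^1(\iota^*\cN)$ is the class of the cocycle $\gamma\mapsto\gamma\rho_i-\rho_i$. The difference
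\[
w=\rho_3-\rho_2=\pm\,\bar v_2^{-1}\bar v_3^{-1}(v_2\wedge v_3)
\]
generates $\Hom(\fw,\fl)$, and $p^mw$ is a constant unit multiple of $\iota^*\mathbf n$. We also have $\gamma w/w\in1+p^m\hO^+$.

Since $p$ is odd, $\iota^*\vartheta_2\cup\iota^*\vartheta_2=0$. Therefore
\[
\iota^*\tilde\eta=\iota^*\eta\cup\iota^*\vartheta_2\cup[\gamma w-w].
\]
Dividing the last cocycle by the generator $p^mw$ gives
\[
p^{-m}\Big(\frac{\gamma w}{w}-1\Big)\equiv p^{-m}\log\frac{\gamma w}{w}\pmod{p^m}.
\]
The right side is a cocycle with values in $\hO^+$. Let $\mathfrak L\in H^1(X^\circ_{\Q_p},\hO^+)$ be its class. The class we want is then a unit times the reduction of
\begin{equation}\label{integral}
\Tr_X(\iota^*\eta\cup\iota^*\vartheta_2\cup\mathfrak L)\in H^1(G_p,\cO_C).
\end{equation}

We compute \eqref{integral} after inverting $p$. Then $\iota^*\vartheta_2=\vartheta$, and $\Hom(\fw,\fl)=(\Omega^1_X)^{-1}\otimes\hO(1)$. On a small affinoid of $X^\circ$ write
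\[
w=g\cdot\partial\otimes\zeta .
\]
Here $\partial$ is a nowhere vanishing vector field, $\zeta$ is a generator of $\Z_p(1)$ given by the Weil pairing, and $g$ is a unit on the tower. At a cusp one takes a logarithmic vector field and the Kummer \'etale tower. Thus
\[
\log(\gamma w/w)=\log\chi(\gamma)+\log(\gamma g/g).
\]

Choose a unit $g_0$ at some finite level such that $g/g_0$ is close to $1$. On an open subgroup, the second term is the coboundary of $\log(g/g_0)$. So its class vanishes once $p$ is inverted. Hence $p^m\mathfrak L-\log\chi$ is locally trivial in the analytic topology, and it comes from a class $\mu\in H^1(X^\circ,\cO_X)$.

The product $\iota^*\eta\cup\mu$ is a coherent class whose support is closed in $X$. Its image in $H^2(X,\Omega^1_X)$ is zero because $X$ is a curve. So $\mu$ contributes nothing to \eqref{integral}, which therefore equals
\[
p^{-m}\Tr_X(\iota^*\eta\cup\vartheta)\cdot\log\chi .
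\]
The formula now follows from (C3). The last assertion follows from \eqref{trace} and (C4).
\end{proof}

\subsection{An eigenvector in \'etale cohomology}

\begin{theorem}\label{eigenvector}
For each $m\geq m_0$ there is a $G_p$-invariant element
\[
\bar x_m\in(M_W^\sharp/M_W^+)\otimes\cO_C/p^m
\]
on which $\T_0$ acts through $\theta$, and such that $\bar\Delta_m\cup\bar x_m\in H^1(G_p,\cO_C/p^m)$ has order at least $p^{m-c}$.
\end{theorem}

\begin{proof}
By Hida's lemma, a unit multiple of $\tilde\eta$ modulo $p^m$ lifts to a class $\xi\in H^3(G_p,\cC_m'')$ on which $\T_0$ acts through $\theta$. Applying $U$ to $\xi$ only multiplies it by a unit.

By Proposition \ref{vanishing}, after replacing $\xi$ by some $pU^s\xi$, its boundary vanishes in $H^4(\cC_m')$. So the boundary vanishes in $H^4(G',\cC_m')$ for an open subgroup $G'\subset G_p$. Let $I=\Z[G_p/G']$, and let $I'$ be the kernel of the augmentation $I\to\Z$. Then $\xi$ extends to a morphism of fibre sequences
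\[
(I'\to I\to\Z)[-3]\longrightarrow(\cC_m'\to\cC_m\to\cC_m'').
\]

Compose it with $p^cU^s$ and with \eqref{diagram}. The left square of the composite consists of modules placed in a single degree, and this square determines the whole morphism. The group $I'$ is finitely generated. So by Proposition \ref{lower}, the map $I'\to\bar N\otimes\cO_C/p^m$ is zero for large $s$.

The map $I\to\bar M_W\otimes\cO_C/p^m$ then factors through $\Z$. It defines an invariant element $\bar x_m$, and the induced map on cones gives
\[
\bar\Delta_m\cup\bar x_m=\pm\,b(p^cU^s\xi).
\]
This class has the required order by Theorem \ref{reciprocity}.

Let $x\in H^3(\cC_m)$ be the image of a basis element of $I$, so that $\bar x_m=p^c\psi(U^sx)$. For large $s$, Proposition \ref{lower} places $\bar x_m$ in $(M_W^\sharp/M_W^+)\otimes\cO_C/p^m$. If $T$ is one of the finitely many generators of $\T_0$, then $(T-\theta(T))x$ restricts to zero on $Y$. It therefore comes from $H^3(\cC_m')$. Increasing $s$ and applying Proposition \ref{lower} once more, we get $(T-\theta(T))\bar x_m=0$.
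\end{proof}

\section{Application to the Mordell--Weil group}\label{S6}

Since $A$ is ordinary at $p$, the representation $V^\vee|_{G_p}$ has a four-dimensional unramified subrepresentation $V^\vee_{\mathrm{ur}}$. Inertia acts on the quotient by $\chi^{-1}$. By admissibility, $\varphi$ has eight distinct eigenvalues on $V^\vee$. In particular $V^\vee_{\mathrm{ur}}$ is a direct sum of four $G_p$-stable lines. A class in $H^1(\Q_p,V)$ has a \emph{component} in $H^1(\Q_p,\ell^\vee)$ for each such line $\ell$.

\begin{prop}\label{class}
For each refinement, $\theta(\mathbf u_5)$ is the eigenvalue of $\varphi$ on one of these lines, say $\ell$. There is a class in $H^1(G_{\Q,\Sigma},V)$ whose component for $\ell$ is non-zero and whose other three components vanish.
\end{prop}

\begin{proof}
Write $M_m^+\subset M_m^\sharp\subset M/p^m$ for the reductions of $M_W^+\subset M_W^\sharp$. Put $a=\theta(\mathbf u_5)$ and $f_0=\prod_{j=1}^4(a-\theta(\mathbf u_j))$. By \eqref{distinct}, $f_0\neq0$. Proposition \ref{galois} and the congruences \eqref{weights} give
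\begin{equation}\label{relations}
\begin{gathered}
F(\varphi)M_m^+=0,\qquad(\varphi-\mathbf u_5)M_m^\sharp\subset M_m^+,\\
(\tau-1)M_m^\sharp\subset M_m^+,\qquad(\tau-\chi(\tau)^{-1})^3(M/p^m)\subset M_m^\sharp .
\end{gathered}
\end{equation}
In this proof $\varphi$ and $\tau$ act $\cO_C$-linearly on $M\otimes\cO_C$. Invariance under $G_p$ always refers to the diagonal action.

\emph{Step 1: an eigenvector in $M$.} Lift $\bar x_m$ to $x_m\in M_m^\sharp\otimes\cO_C$, and put $y_m=F(\varphi)x_m$. Its image modulo $M_m^+$ is $f_0\bar x_m$. By \eqref{relations}, $y_m$ is killed by the operators
\[
T-\theta(T)\quad(T\text{ a generator of }\T_0),\qquad\varphi-a,\qquad F(\varphi)(\tau-1).
\]
These are finitely many endomorphisms of $M$, independent of $m$. Let $M_0\subset M$ be their common kernel. By the theory of elementary divisors, $p^cy_m\in M_0\otimes\cO_C/p^m$. The order of $\bar x_m$ is unbounded, so $M_0\neq0$.

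By Proposition \ref{galois}(1), we can write $M[\ker\theta][1/p]=V^\vee\otimes R$ with trivial Galois action on $R$. So $a$ is an eigenvalue of $\varphi$ on $V^\vee$, and $M_0[1/p]=\ell\otimes R$ for its eigenline $\ell$. If $\ell$ had non-zero image in $V^\vee/V^\vee_{\mathrm{ur}}$, then $F(\varphi)(\tau-1)$ would multiply that image by $f_0(\chi(\tau)^{-1}-1)\neq0$. Hence $\ell\subset V^\vee_{\mathrm{ur}}$, and $M_0$ is stable under $G_p$.

\emph{Step 2: the component for $\ell$.} For $\sigma\in G_p$ acting diagonally, $(\sigma-1)p^cy_m$ lies both in $M_0\otimes\cO_C/p^m$ and in $M_m^+\otimes\cO_C$. The operator $F(\varphi)$ acts by $f_0$ on the first module and by zero on the second. So $f_0p^cy_m$ is invariant.

Its cup product with $\Delta_m$ is $f_0^2p^c\,\bar\Delta_m\cup\bar x_m$. By Theorem \ref{eigenvector}, the image of $\Delta_m$ in $H^1(G_p,M_0^\vee/p^m)$ therefore has order at least $p^{m-c}$.

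The groups $H^1(G_{\Q,\Sigma},M^\vee/p^j)$ are finite. So a subsequence of the classes $\Delta_m\bmod p^m$ converges to a class $\Delta\in H^1(G_{\Q,\Sigma},M^\vee)$. Since $\ell$ is unramified and non-trivial, $H^1(G_p,M_0^\vee/p^m)$ differs from $H^1(G_p,M_0^\vee)/p^m$ by a group of bounded order. The lower bound on orders now shows that the image of $\Delta$ in $H^1(G_p,M_0^\vee)$ is not torsion.

\emph{Step 3: the other components.} Let $\ell'$ be another of the four lines. The operator $(\varphi-\mathbf u_5)(\tau-\chi(\tau)^{-1})^3$ is a non-zero scalar on $\ell'\otimes R$. By \eqref{relations} it maps $M/p^m$ into $M_m^+$, and $\Delta_m|_{G_p}$ vanishes on $M_m^+$ by Lemma \ref{balanced}. So $\Delta|_{G_p}$ vanishes on $\ell'\otimes R$.

By Step 2 we can choose an element of $R$ such that $\Delta|_{G_p}$ is non-zero on the corresponding copy of $\ell$. The pullback of $\Delta$ along the resulting embedding $V^\vee\to M[1/p]$ is the required class.
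\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may extend scalars to $E$. For an abelian variety with good ordinary reduction,
\[
H^1(\Q_p,V)/H^1_f(\Q_p,V)=\bigoplus_\ell H^1(\Q_p,\ell^\vee).
\]
Each of the four summands is a line, because $\ell$ is a non-trivial unramified character. By \eqref{distinct} the four refinements give the four different lines $\ell$. So Proposition \ref{class} proves surjectivity.

Now let $x\in H^1_f(\Q,V)$. The group $H^1(\Q_v,V)$ vanishes for every place $v\neq p$. By global reciprocity, the localization $x_p$ is orthogonal to every global class under the local Tate pairing. This pairing identifies $H^1_f(\Q_p,V)$ with the dual of $H^1(\Q_p,V)/H^1_f(\Q_p,V)$. Hence $x_p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose an admissible prime $p$, and let $P\in A(\Q)$. By Theorem \ref{B}, the Kummer class of $P$ vanishes in $H^1(\Q_p,V)$. The kernel of the Kummer map $A(\Q_p)\to H^1(\Q_p,V)$ is the torsion subgroup of $A(\Q_p)$, which is finite. So $A(\Q)$ is finite.
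\end{proof}

\end{document}
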